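\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Lie}{\mathcal{L}}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[section]

\begin{document}

\title[Static black holes in de Sitter space]{Failure of static black hole uniqueness for a positive cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the static vacuum Einstein equations with positive cosmological constant,
$$\nabla^2V=V(\Ric_\gamma-3\gamma),\qquad \Delta_\gamma V+3V=0,$$
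on a compact three-manifold $(M,\gamma)$, with $V>0$ inside and $V=0$ on the boundary. The uniqueness problem for these equations asks whether the de Sitter, Nariai and Schwarzschild--de Sitter solutions are the only simply connected ones. We prove that they are not: for every $N\ge2$ there are solutions with $N$ black holes inside one cosmological horizon. The black holes are small, have arbitrary limiting mass ratios, and cluster at the maximum of the first Dirichlet eigenfunction of the hemisphere. Some of the solutions have a finite isometry group.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $M$ be a compact, connected three-manifold with nonempty boundary. We look for a Riemannian metric $\gamma$ and a function $V$, both smooth up to the boundary, such that
\begin{equation}\label{static}
\begin{cases}
\nabla^2V=V(\Ric_\gamma-3\gamma),\quad \Delta_\gamma V+3V=0,\quad V>0&\text{in } M\setminus\partial M,\\
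V=0&\text{on }\partial M.
\end{cases}
\end{equation}
These equations say that $-V^2dt^2+\gamma$ is a vacuum spacetime with cosmological constant $\Lambda=3$. The components of $\partial M$ are its \emph{horizons}. The classical simply connected solutions are the round hemisphere (de Sitter), which has one horizon, and the Nariai and Schwarzschild--de Sitter solutions on $[0,1]\times S^2$, which have two. The \emph{uniqueness problem} is to decide whether this list is complete.

For $\Lambda=0$ the corresponding question has a positive answer. In 1967 Israel \cite{I} characterized the Schwarzschild solution among asymptotically flat static black holes, see also Robinson \cite{Ro}. In 1987 Bunting and Masood-ul-Alam \cite{BMa} proved that several black holes cannot be in static equilibrium.

Problem \eqref{static} also arose in the work of Fischer and Marsden \cite{FM} on the scalar curvature map, whose linearization fails to be onto at a closed manifold carrying such a function $V$. Kobayashi \cite{K} and Lafontaine \cite{L} classified the locally conformally flat solutions; the simply connected solutions of \eqref{static} in this class are the three above. Boucher, Gibbons and Horowitz \cite{BGH} proved a sharp area bound for a connected horizon. Further classification and uniqueness theorems are due to Qing and Yuan \cite{QY}, Ambrozio \cite{Am}, Borghini and Mazzieri \cite{BM}, and Borghini, Chru\'sciel and Mazzieri \cite{BCM}. They require additional hypotheses on the curvature, on the surface gravities, or on the set where $V$ is maximal.

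In 2023 Dias, Gibbons, Santos and Way \cite{DGSW} gave strong evidence that such hypotheses are needed. They observed that, in the Newtonian approximation, cosmic expansion balances the attraction of point masses placed at a central configuration. They then computed numerically a static solution with two equal black holes. This is the closest earlier work, and it predicts the equilibria found below. The spacetimes with many black holes constructed by Hintz \cite{H} are of a different kind, since they are not static. To our knowledge, the existence of a simply connected solution of \eqref{static} outside the classical list had not been proved.

Our main result answers the uniqueness problem in the negative.

\begin{teo}\label{teo1}
Let $N\ge2$ and $\mu_1,\dots,\mu_N>0$. For every small $\ve>0$, Problem \eqref{static} has a solution in which $M$ is diffeomorphic to a closed ball with $N$ open balls removed. Its horizons $\Sigma_0,\dots,\Sigma_N$ have areas
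$$|\Sigma_0|=4\pi+o(1),\qquad |\Sigma_i|=16\pi(\ve^3\mu_i)^2(1+o(1)),\quad i=1,\dots,N,$$
as $\ve\to0$. If $N\ge3$ and the $\mu_i$ are equal, the solution can be chosen so that $(M,\gamma)$ has a finite isometry group.
\end{teo}

Together with the classical examples, this shows that $S^3$ with any positive number of balls removed carries a solution. Doubling along the boundary gives a smooth metric on the connected sum of $N$ copies of $S^1\times S^2$ with a nonzero solution of $\nabla^2V-(\Delta V)\gamma-V\Ric=0$. By \cite{K,L} these metrics are not locally conformally flat.

The idea of the construction comes from del Pino and Mu\~noz \cite{dPM}. They solved $\Delta u+e^u=s\phi_1+h$ in a planar domain, for large $s$, by placing any number of bubbles near one maximum point of the first eigenfunction $\phi_1$. The bubbles attract each other, $\phi_1$ drives them apart, and the reduced energy has an interior maximum at which the two effects balance. In the de Sitter solution, $V$ is exactly the first Dirichlet eigenfunction $\phi_1$ of the hemisphere, and $\phi_1\approx1-|x|^2/2$ near the pole. We use Schwarzschild metrics of masses $m_i=\ve^3\mu_i$ as bubbles, centered at $\xi_i=\ve a_i$. The counterpart of their reduced energy is
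$$\sum_im_i\phi_1(\xi_i)-\sum_{i<j}\frac{m_im_j}{|\xi_i-\xi_j|}=\ve^3\sum_i\mu_i+\ve^5F(a)+o(\ve^5),$$
where
\begin{equation}\label{F}
F(a)=-\frac12\sum_i\mu_i|a_i|^2-\sum_{i<j}\frac{\mu_i\mu_j}{|a_i-a_j|}.
\end{equation}
We will prove that the obstruction to solving \eqref{static} is, at main order, $\nabla F$.

It is convenient to restate the differential equations in \eqref{static} as
\begin{equation}\label{einstein}
\Ric(g)=3g,\qquad g=V^2dt^2+\gamma .
\end{equation}
We make \eqref{einstein} elliptic by DeTurck's device \cite{DeT}, in the Bianchi gauge that is customary in gluing Einstein metrics, see \cite{Bi}. The remaining sections carry out the reduction and lead to Theorem \ref{teo2}, which describes the solutions and allows more general configurations. All our solutions have at least three horizons. The conjecture of \cite{BGH} that the hemisphere is the only solution with connected boundary is not addressed here.

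\section{Preliminaries and ansatz for the solution}\label{s2}

We fix $\mu_1,\dots,\mu_N>0$ and a configuration $a^*\in(\R^3)^N$ of distinct points. We also fix a closed subgroup $G\subset O(3)$ which permutes these points and preserves their masses: $\sigma a_i^*=a^*_{\sigma(i)}$ and $\mu_{\sigma(i)}=\mu_i$ for $\sigma\in G$. Consider the vector space
$$\cS=\{a\in(\R^3)^N:\ \sigma a_i=a_{\sigma(i)}\text{ for all }\sigma\in G\text{ and all } i\}.$$
By invariance, $\nabla F(a)\in\cS$ when $a\in\cS$. We assume:
\begin{itemize}
\item[(H1)] no nonzero skew-symmetric matrix commutes with all of $G$;
\item[(H2)] $a^*$ is a nondegenerate critical point of $F|_\cS$.
\end{itemize}
Examples are given in Section \ref{s6}. Let $\cO\subset\cS$ be a small closed ball centered at $a^*$, in which $F$ has no other critical point and $|a_i-a_j|\ge4d>0$ for $i\ne j$. For $a\in\cO$ and small $\ve$ we set
$$\xi_i=\ve a_i,\qquad b_i=\tfrac12\ve^3\mu_i,\qquad r_i=|x-\xi_i|,\qquad \rho=\min_ir_i,$$
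$$M=\{x\in\R^3:\ |x|\le2,\ r_i\ge b_i\text{ for all }i\}.$$
Constants $C$ never depend on $\ve$ or on $a\in\cO$.

\medskip
To a pair of functions $\Psi=(u,w)$ on a domain of $\R^3$ we associate the metric
$$g[\Psi]=e^{2u}dt^2+e^{2w}|dx|^2 .$$
In the orthonormal frame $e^{-u}\partial_t$, $e^{-w}\partial_{x_k}$, its Ricci tensor is $e^{-2w}\cR(\Psi)$. By the formulas for warped products and conformal changes, the matrix $\cR(\Psi)$ is block diagonal, with blocks
\begin{equation}\label{ricci}
\begin{split}
\cR_{00}={}&-\Delta u-\partial u\cdot\partial(u+w),\\
\cR_{\rm sp}={}&-\partial^2(u+w)+\partial w\otimes\partial w-\partial u\otimes\partial u+\partial u\otimes\partial w+\partial w\otimes\partial u\\
&-\big(\Delta w+\partial w\cdot\partial(u+w)\big)I.
\end{split}
\end{equation}
Here $\partial$, $\partial^2$ and $\Delta$ are the Euclidean gradient, Hessian and Laplacian. In particular
\begin{equation}\label{bilinear}
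\cR(\Psi+\Psi')=\cR(\Psi)+\cR(\Psi')+Q(\partial\Psi,\partial\Psi'),
\end{equation}
where $Q$ is bilinear with constant coefficients.

We use two exact solutions,
$$\Psi_0(x)=\Big(\log\frac{4-|x|^2}{4+|x|^2},\ \log\frac4{4+|x|^2}\Big),\qquad
\Psi_S(y)=\Big(\log\frac{|y|-1}{|y|+1},\ 2\log\Big(1+\frac1{|y|}\Big)\Big).$$
With $t$ taken modulo $2\pi$, the metric $g[\Psi_0]$ extends across $|x|=2$ to the unit sphere $S^4\subset\R^2\oplus\R^3$. The metric $g_S=g[\Psi_S]$, whose time variable we call $\tau$, is the Ricci-flat Schwarzschild metric of mass $2$. If $s=\log|y|$ and $\Omega$ is the round metric of $S^2$, then
\begin{equation}\label{gS}
g_S=\tanh^2(s/2)\,d\tau^2+16\cosh^4(s/2)\,(ds^2+\Omega).
\end{equation}
With $(s,\tau/8)$ as polar coordinates, it extends smoothly to $X_S=\R^2\times S^2$.

Let $\chi$ be a smooth function with $0\le\chi\le1$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $1\le i\le N$ put
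$$\Psi_i(x)=\Psi_S\Big(\frac{x-\xi_i}{b_i}\Big),\qquad H_i=\Psi_0+\sum_{j\ge1,\ j\ne i}\Psi_j .$$
Our approximate solution is the $G$-invariant metric $\bar g=g[\Psi]$, where
\begin{equation}\label{ansatz}
\Psi=(u,w)=\Psi_0+\chi(2|x|)\sum_{j=1}^N\Psi_j-\sum_{i=1}^N\chi(r_i/b_i)\big(H_i-H_i(\xi_i)\big).
\end{equation}
It equals $g[\Psi_0]$ for $|x|\ge3/2$. For $r_i\le d\ve$ we have $|\partial^kH_i|\le C_k\ve^{2-k}$ for all $k\ge0$, and
$$\Psi=\Psi_i+H_i(\xi_i)+\Theta_i,\qquad \Theta_i=\big(1-\chi(r_i/b_i)\big)\big(H_i-H_i(\xi_i)\big).$$
The constant $H_i(\xi_i)=(u_i^0,w_i^0)=O(\ve^2)$ is absorbed by a change of scale. Set $\lambda_i=b_ie^{w_i^0}$ and introduce the \emph{inner variables} $y=(x-\xi_i)/b_i$, $\tau=e^{u_i^0}t/\lambda_i$. Then, for $r_i\le d\ve$,
\begin{equation}\label{inner}
\bar g=\lambda_i^2\,\hat g,\qquad \hat g=g[\Psi_S+\Theta_i],\qquad |\partial_y^k\Theta_i|\le C_k\,\ve^4|y|^{1-k},
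\end{equation}
and $\hat g=g_S$ for $|y|\le2$.

\medskip
A tensor field on $\R\times(M\setminus\partial M)$ is called \emph{static} if it is invariant under translations and reflections of $t$. Over $\{|x|>3/2\}$ and over each $\{r_i<2b_i\}$, we make time periodic as above and add the horizon. This gives an open subset of $S^4$ or of $X_S$, called a \emph{horizon chart}, on which $\bar g$ is smooth. Fix $\theta\in(0,1)$. A static tensor is of class $C^{k,\theta}$ if it is so in the interior and extends with this regularity to each horizon chart. The periods in different charts need not agree, because static tensors do not depend on $t$.

Static functions are integrated against $dm=e^{u+3w}dx$. In each horizon chart this is the Riemannian volume divided by the period. Hence, by a partition of unity, integration by parts produces no boundary terms. The corresponding measure for $g_S$ is denoted by $dm_S$.

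For $x\in M$ let $\mathcal B_x$ be the $\bar g$-ball of radius $c_0\rho(x)$ about a point over $x$, with $c_0$ small and fixed. We take it in a horizon chart if $|x|\ge7/4$ or some $r_i\le3b_i/2$, and in $\R\times(M\setminus\partial M)$ otherwise. By \eqref{ansatz} and \eqref{inner}, the metrics $\rho(x)^{-2}\bar g$ have uniformly bounded geometry of all orders on these balls. For a static tensor $T$ let
$$|T|_{k,x}=\sum_{j=0}^k\rho(x)^j\sup_{\mathcal B_x}|\nabla^jT|+\rho(x)^{k+\theta}[\nabla^kT]_{\theta,\mathcal B_x}.$$
We work with the norms
$$\|T\|_*=\sup_{x\in M}\rho(x)^{\delta}|T|_{2,x},\qquad \|T\|_{**}=\sup_{x\in M}\rho(x)^{2+\delta}|T|_{0,x},\qquad \delta=\frac14 .$$

\begin{lema}\label{error}
The error $E=\Ric(\bar g)-3\bar g$ satisfies
$$\rho^2|E|+\rho^3|\nabla E|\le C\ve^3(\ve+\rho).$$
In particular $\|E\|_{**}\le C\ve^3$.
\end{lema}

\begin{proof}
We have $E=0$ for $|x|\ge3/2$ and $E=-3\bar g$ for $r_i\le2b_i$, so the bound holds there. Elsewhere the quantities $\rho^k\partial^k\Psi$ are bounded, and it suffices to estimate the matrix $\cR(\Psi)-3e^{2w}I$.

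For $2b_i\le r_i\le3b_i$, \eqref{inner} gives $\rho^2|E|\le C\ve^4$. For $1\le|x|\le3/2$, the difference $\Psi-\Psi_0$ is $O(\ve^3)$ with all its derivatives, so $E=O(\ve^3)$.

In the remaining region $\Psi=\sum_{j=0}^N\Psi_j$. Writing $\Psi_0=(u_0,w_0)$, we get from \eqref{bilinear}
$$\cR(\Psi)-3e^{2w}I=\sum_{0\le j<l\le N}Q(\partial\Psi_j,\partial\Psi_l)+3(e^{2w_0}-e^{2w})I.$$
Here $|\partial\Psi_0|\le C(\ve+\rho)$, and $|\partial^k\Psi_j|\le C_k\ve^3r_j^{-1-k}$ for $j\ge1$. At most one of the $r_j$ is smaller than $d\ve$. So every term is bounded by $C\ve^3(\ve+\rho)\rho^{-2}$. In all regions, one more derivative costs at most a factor $C/\rho$.
\end{proof}

We now fix the gauge. For a metric $g$, a symmetric $2$-tensor $h$ and a $1$-form $\omega$, let
$$B_gh=-\dv_gh+\tfrac12d\tr_gh,\qquad D_g\omega=\tfrac12\Lie_{\omega^\sharp}g,\qquad P_g\omega=\nabla^*\nabla\omega-\Ric_g(\omega).$$
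We recall the standard identities \cite[Chapter 1]{Be}
\begin{equation}\label{ident}
\Ric_g'(h)=\tfrac12\Delta_Lh-D_gB_gh,\qquad B_g\Ric(g)=B_gg=0,\qquad 2B_gD_g=P_g .
\end{equation}
Here $\Ric'_g$ is the linearized Ricci operator, and
$$\Delta_Lh=\nabla^*\nabla h+\Ric\circ h+h\circ\Ric-2\mathring Rh$$
is the Lichnerowicz Laplacian. We seek $g=\bar g+h$, with $h$ small, static and $G$-invariant, such that
\begin{equation}\label{gauged}
\cP(h):=\Ric(g)-3g+D_gB_{\bar g}h=0 .
\end{equation}
By \eqref{ident},
$$\cP(h)=E+Lh+\cN(h),\qquad L=\tfrac12\Delta_L-3,$$
where $\Delta_L$ refers to $\bar g$. The remainder $\cN(h)$ is a sum of contractions of $h\otimes\nabla^2h$ and $\nabla h\otimes\nabla h$, with coefficients that are universal smooth functions of $h$. Since $\rho\ge\ve^3/C$,
\begin{equation}\label{quad}
\|\cN(h)-\cN(h')\|_{**}\le C\ve^{-3/4}\big(\|h\|_*+\|h'\|_*\big)\|h-h'\|_*
\end{equation}
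whenever $\|h\|_*,\|h'\|_*\le\ve$.

\section{The linearized problem}

The operator $L$ has an approximate kernel, due to translations of the black holes. For $e\in\R^3$ define on $X_S$
$$f_e=(1+|y|^{-2})\,e\cdot y=2\cosh s\ \frac{e\cdot y}{|y|},\qquad K_e=\nabla^2f_e=D_{g_S}df_e .$$
The function $f_e$ is smooth. It is $g_S$-harmonic, because it satisfies the Euclidean equation $\dv\big((1-|y|^{-2})\partial f_e\big)=0$. Hence $P_{g_S}df_e=0$, and so $B_{g_S}K_e=0$. Also $\Ric'_{g_S}(K_e)=0$, since $K_e$ is a Lie derivative of $g_S$. Therefore
\begin{equation}\label{K}
\Delta_LK_e=0,\qquad \tr K_e=0,\qquad |K_e|+|y||\nabla K_e|\le C|e||y|^{-2}.
\end{equation}
Let $\chi_0=\chi(3|y|/2)$, which is supported in $|y|\le2$. By rotation invariance,
\begin{equation}\label{A}
\int\chi_0\langle K_e,K_{e'}\rangle\,dm_S=A\,e\cdot e'
\end{equation}
for a constant $A$. We have $A>0$, because the horizon is a totally geodesic sphere on which $f_e$ is not constant if $e\neq0$.

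For $c\in(\R^3)^N$, let $Z(c)$ be the static tensor which equals $\chi_0K_{c_i}$ in the inner variables at $\xi_i$, for each $i$, and vanishes elsewhere. It is $G$-invariant if $c\in\cS$, and $\|Z(c)\|_{**}$ is comparable to $\ve^{3\delta}|c|$. Given $f$, we look for $h$ and $c\in\cS$ with
\begin{equation}\label{linear}
\begin{cases}
Lh=f+Z(c),\\
\int\langle h,Z(c')\rangle\,dm=0\quad\text{for all }c'\in\cS .
\end{cases}
\end{equation}
From now on, all tensors over $M$ are static and $G$-invariant. By averaging over $G$, the orthogonality in \eqref{linear} then holds for all $c'\in(\R^3)^N$.

\begin{prop}\label{plin}
Let $\ve$ be small and $a\in\cO$.

{\rm(i)} For every symmetric $2$-tensor $f\in C^{0,\theta}$, Problem \eqref{linear} has a unique solution $(h,c)\in C^{2,\theta}\times\cS$, and $\|h\|_*\le C\|f\|_{**}$.

{\rm(ii)} Every $1$-form $\omega\in C^{2,\theta}$ satisfies $\|\omega\|_*\le C\|P_{\bar g}\omega\|_{**}$.
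\end{prop}

We first determine the kernels on the two model spaces, and then argue by blow-up.

\begin{lema}\label{sphere}
On $S^4$, the operator $\frac12\Delta_L-3$ is injective on symmetric $2$-tensors, and $P$ is injective on static $G$-invariant $1$-forms.
\end{lema}

\begin{proof}
The eigenvalues of $-\Delta_{S^4}$ are $l(l+3)$, so $6$ is not one of them. The operator $\Delta_L-6$ acts as $-\Delta_{S^4}-6$ on the trace and as $\nabla^*\nabla+2$ on the trace-free part. This proves the first assertion.

On $1$-forms, $P$ is the Hodge Laplacian minus $6$. If $P\omega=0$, then $(\Delta_{S^4}+6)\dv\omega=0$, so $\dv\omega=0$. It follows that $0=\int\langle P\omega,\omega\rangle=2\int|D\omega|^2$. Thus $\omega$ is dual to a Killing field, given by a skew-symmetric matrix on $\R^2\oplus\R^3$ which commutes with $O(2)\times G$. Commuting with $O(2)$ leaves only the $3\times3$ block, and this vanishes by (H1).
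\end{proof}

The next lemma is a form of the linear rigidity of the Schwarzschild metric, which goes back to Regge and Wheeler \cite{RW}. We give a direct proof. It linearizes the quantity used by Robinson \cite{Ro}, in the cylindrical variables of Agostiniani and Mazzieri \cite{AM}.

\begin{lema}\label{schw}
Let $h$ be a smooth static symmetric $2$-tensor on $X_S$ such that $\Delta_Lh=0$ and $|h|+|y||\nabla h|\le C|y|^{-\delta}$. Then $h=K_e$ for some $e\in\R^3$.
\end{lema}

\begin{proof}
The linearized Bianchi identity and \eqref{ident} give $\nabla^*\nabla(Bh)=B\Delta_Lh=0$. So $|Bh|^2$ is subharmonic and tends to zero at infinity. Hence
\begin{equation}\label{linvac}
Bh=0,\qquad \Ric'_{g_S}(h)=0 .
\end{equation}

\emph{Step 1: cylindrical variables.} Write a static metric $V^2d\tau^2+\gamma$ with $0<V<1$ in the form
$$V=\tanh(\varphi/2),\qquad \gamma=16\cosh^4(\varphi/2)\,q .$$
It is Ricci-flat if and only if $U=\log V$ is harmonic for the metric $V^2\gamma$ and $\Ric(V^2\gamma)=2\,dU\otimes dU$. We have $V^2\gamma=4\sinh^2\!\varphi\;q$ and $dU=d\varphi/\sinh\varphi$. By the formula for a conformal change, the equations become
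\begin{equation}\label{cyl}
\Delta_q\varphi=0,\qquad \Ric_q=\coth\varphi\ \nabla^2\varphi-d\varphi\otimes d\varphi+|d\varphi|_q^2\,q .
\end{equation}
Bochner's formula then gives
\begin{equation}\label{bochner}
\Delta_q|d\varphi|_q^2-\coth\varphi\,\big\langle d\varphi,d|d\varphi|_q^2\big\rangle_q=2|\nabla^2\varphi|_q^2 .
\end{equation}
By \eqref{gS}, the metric $g_S$ corresponds to $\varphi=s$ and $q=ds^2+\Omega$ on $[0,\infty)\times S^2$.

Write $h=h_{00}V^2d\tau^2+\dot\gamma$. The induced variations are
$$\dot\varphi=\tfrac12h_{00}\sinh s,\qquad \dot q=\frac{\dot\gamma}{16\cosh^4(s/2)}-2\tanh(s/2)\,\dot\varphi\,q .$$
They are smooth up to $s=0$. By \eqref{linvac} they solve the linearizations of \eqref{cyl} and \eqref{bochner}. Let $Y$ be a vector field with $s$-component $\dot\varphi$, whose $S^2$-component is chosen, by integration in $s$, so that $\dot q-\Lie_Yq$ has no mixed components. It is smooth up to $s=0$. After subtracting $\Lie_Y(\varphi,q)$, the variation has the form
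$$\big(0,\ 2\nu\,ds^2+k(s)\big),\qquad \nu=\tfrac12\dot q_{ss}-\partial_s\dot\varphi=O(e^{(1-\delta)s}),$$
where $k(s)$ is a symmetric $2$-tensor on $S^2$.

\emph{Step 2: $\nu=0$.} Since $|d\varphi|_q\equiv1$ for $g_S$, the variation of $|d\varphi|_q^2$ is unchanged by subtracting a Lie derivative, and it equals $-2\nu$. At $s=0$ we have $|d\varphi|_q=8|dV|_\gamma$. The variation of $|dV|_\gamma^2$ there is $|dV|^2_\gamma\,(h_{00}-h(n,n))$, where $n$ is the unit normal. This vanishes, because $h$ is continuous on $\R^2\times S^2$ and invariant under rotations of $\R^2$. Thus $\nu=0$ at $s=0$.

Since $\nabla^2\varphi=0$ for $g_S$, linearizing \eqref{bochner} gives
$$\nu_{ss}-\coth s\ \nu_s+\Delta_\Omega\nu=0 .$$
The function $\cosh s$ solves the same equation. Given $\eta>0$, we have $|\nu|\le\eta\cosh s$ for $s$ small and for $s$ large. By the maximum principle this holds everywhere. Hence $\nu=0$.

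\emph{Step 3: $h$ is a Lie derivative.} With $\nu=0$, the first equation in \eqref{cyl} gives $\tr\partial_sk=0$. By the Codazzi equation, the mixed components of the second give $\dv\partial_sk=0$. A trace-free and divergence-free symmetric tensor on $S^2$ vanishes. So $k$ does not depend on $s$.

The tangential components of \eqref{cyl} now say that $k$ preserves the Gauss curvature to first order. By the fact about $S^2$ just used, we can write $k=\Lie_{Y'}\Omega+\psi\Omega$. Then $(\Delta_\Omega+2)\psi=0$, so $\psi\Omega=-\nabla^2\psi$ is also a Lie derivative of $\Omega$. We conclude that $h=\Lie_Xg_S$ for $|y|>1$, where $X$ is a static vector field which is bounded near $|y|=1$.

\emph{Step 4: identification of $X$.} Let $r=|y|$, and let $X_j$ be the components of the dual $1$-form in the coordinates $y$. For $r\ge2$,
$$\partial_jX_l+\partial_lX_j=h_{jl}+2\Gamma_{jl}^nX_n,\qquad |\Gamma|+r|\partial\Gamma|\le Cr^{-2}.$$
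Second derivatives of $X$ are linear combinations of first derivatives of the left side. Therefore
$$|\partial^2X|\le C\big(r^{-1-\delta}+r^{-2}|\partial X|+r^{-3}|X|\big).$$
Gronwall's inequality, applied to $\sup_{2\le|y|\le r}|\partial X|$, shows that $\partial X$ is bounded. Hence $\partial^2X=O(r^{-1-\delta})$, and $\partial X$ tends to a constant skew-symmetric matrix at the rate $r^{-\delta}$. Rotations are Killing fields of $g_S$. After subtracting one, we have $\partial^jX=O(r^{1-\delta-j})$ for $j\le2$.

By \eqref{linvac} and \eqref{ident}, $\nabla^*\nabla X=0$. So the Euclidean Laplacian of $X_j$ is $O(r^{-2-\delta})$. Extend $X_j$ smoothly from $r\ge2$ to $\R^3$. The Newtonian potential of its Laplacian is $O(r^{-\delta})$, and a harmonic function of sublinear growth is constant. Hence $X_j\to e_j$ at infinity, for some $e\in\R^3$.

The function $|X-\nabla f_e|^2$ is therefore bounded and $g_S$-subharmonic on $|y|>1$, and it tends to zero at infinity. The function $\log\tanh(s/2)$ is negative and $g_S$-harmonic, and it tends to $-\infty$ at the horizon. By the maximum principle,
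$$|X-\nabla f_e|^2+\eta\log\tanh(s/2)\le0\qquad\text{for every }\eta>0 .$$
Thus $X=\nabla f_e$ and $h=K_{2e}$.
\end{proof}

\begin{lema}\label{apriori}
For small $\ve$, every solution of \eqref{linear} satisfies $\|h\|_*\le C\|f\|_{**}$, and the estimate in Proposition \ref{plin}{\rm(ii)} holds.
\end{lema}

\begin{proof}
We treat both estimates together. If one fails, there are $\ve_n\to0$, $a^n\in\cO$ and tensors $T_n$ with $\|T_n\|_*=1$, such that either $T_n$ solves \eqref{linear} with data $f_n$ and coefficients $c_n$, or $P_{\bar g}T_n=f_n$. In both cases $\|f_n\|_{**}\to0$. We pass to subsequences when needed.

We first look near $\xi_i$. In the inner variables, let $\tilde T_n=b_i^\delta\lambda_i^{-\ell}T_n$, where $\ell$ is the rank of $T_n$. By \eqref{inner}, these tensors converge in $C^2_{\rm loc}(X_S)$ to a static tensor $\tilde T$ with $|\tilde T|+|y||\nabla\tilde T|\le C|y|^{-\delta}$.

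For $1$-forms, $\nabla^*\nabla\tilde T=0$, so $\tilde T=0$ by the maximum principle. For $2$-tensors, $\|Z(c_n)\|_{**}$ is bounded by the equation. So $b_i^\delta c_{n,i}\to\tilde c$, and
$$\tfrac12\Delta_L\tilde T=\chi_0K_{\tilde c}.$$
Pair this with $K_{\tilde c}$ and integrate over $|y|\le R$. By \eqref{K}, the left side gives only boundary terms, of size $O(R^{-1-\delta})$. So $\tilde c=0$ by \eqref{A}. Lemma \ref{schw} then gives $\tilde T=K_e$, and the orthogonality conditions give $e=0$.

Thus $\tilde T=0$ in both cases, and in the first case $\|Z(c_n)\|_{**}\to0$. Since $\|T_n\|_*=1$, Schauder estimates on the balls $\mathcal B_x$ yield points $x_n$ with
$$\rho_n^\delta|T_n(x_n)|\ge1/C,\qquad \rho_n=\rho(x_n).$$
By what we just proved, $\rho_n/\ve_n^3\to\infty$. There are two possibilities.

Suppose that $\rho_n\to0$. Let $\xi_i$ be the center closest to $x_n$, and use the variables $(t,x-\xi_i)/\rho_n$. The rescaled metrics converge to the flat metric on $\R\times(\R^3\setminus\Pi)$. Here $\Pi$ is the set of finite limits of the points $(\xi_j-\xi_i)/\rho_n$, and it contains $0$. The frame components of $\rho_n^\delta T_n$ converge to harmonic functions on $\R^3\setminus\Pi$, not all zero, which are bounded by $C\operatorname{dist}(\cdot,\Pi)^{-\delta}$. Since $0<\delta<1$, their singularities are removable and they vanish at infinity. This is impossible.

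Suppose instead that $\rho_n\ge1/C$. Then $T_n$ converges to a nonzero, static, $G$-invariant solution $T$ of the homogeneous equation on $S^4\setminus\{x=0\}$, with $|T|\le C|x|^{-\delta}$. The circle $\{x=0\}$ has codimension three. Cutting off a test tensor at distance $\eta$ from it therefore produces an error $O(\eta^{1-\delta})$. So $T$ is a distributional, hence smooth, solution on $S^4$. This contradicts Lemma \ref{sphere}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plin}]
Only the existence in (i) remains. Fix $\ve$ and $a$. For a large constant $C_1$, the operator $L+C_1$ is coercive on the completion of the smooth static tensors in $H^1(dm)$. The Lax--Milgram theorem gives a unique weak solution of $(L+C_1)h=f$, and it is $G$-invariant by uniqueness.

Averaging a local test tensor over the translations and reflections of $t$ gives a static one. So $h$ is a weak solution in every four-dimensional chart, including the horizon charts, and hence $h\in C^{2,\theta}$. The inclusion $C^{2,\theta}\subset C^{0,\theta}$ is compact, so $L$ is Fredholm of index zero.

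Problem \eqref{linear} adds $\dim\cS$ unknowns and $\dim\cS$ conditions, so it also has index zero. It is injective by Lemma \ref{apriori}, and therefore uniquely solvable.
\end{proof}

\section{The projected nonlinear problem}

We now solve \eqref{gauged} up to an element of the approximate kernel:
\begin{equation}\label{nonlinear}
\begin{cases}
\cP(h)=Z(c),\qquad c\in\cS,\\
\int\langle h,Z(c')\rangle\,dm=0\quad\text{for all }c'\in\cS .
\end{cases}
\end{equation}

\begin{prop}\label{pnon}
For small $\ve$ and every $a\in\cO$, Problem \eqref{nonlinear} has a unique solution $(h,c)$ with $\|h\|_*\le\ve$. It satisfies
\begin{equation}\label{size}
\|h\|_*\le C\ve^3,\qquad\text{and hence}\qquad \sup_{x\in M}|h|_{2,x}\le C\ve^{9/4}.
\end{equation}
The map $a\mapsto c(a)$ is continuous on $\cO$.
\end{prop}

\begin{proof}
Let $\mathcal Tf$ denote the tensor $h$ given by Proposition \ref{plin}(i). Problem \eqref{nonlinear} is equivalent to
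$$h=-\mathcal T\big(E+\cN(h)\big).$$
By \eqref{quad}, the right side has Lipschitz constant at most $C\ve^{1/4}$ on the ball $\|h\|_*\le\ve$. By Lemma \ref{error}, its value at $h=0$ has norm at most $C\ve^3$. It is therefore a contraction of this ball, and its fixed point satisfies \eqref{size}.

To prove continuity, fix $\ve$ and $a'\in\cO$, and put $\xi_i'=\ve a_i'$. For $a$ near $a'$, the map
$$x\mapsto x+\sum_i\chi(|x-\xi_i'|/b_i)\,(\xi_i-\xi_i')$$
is a $G$-equivariant diffeomorphism between the two domains $M$. We use it to transport the frame components of static tensors. This identifies the spaces $C^{k,\theta}$ for different $a$, because in the inner variables the horizon charts do not depend on $a$. After this identification, the norms and the maps $E$, $L$, $\cN$, $Z$ and $\mathcal T$ depend continuously on $a$. So do the fixed point and its coefficient $c$.
\end{proof}

\section{Finite-dimensional reduction}

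It remains to choose $a$ so that $c(a)=0$. We first check that this suffices.

\begin{lema}\label{recover}
If $\ve$ is small and $c(a)=0$, then $g=\bar g+h$ has the form $V^2dt^2+\gamma$, where $(M,\gamma,V)$ solves \eqref{static}.
\end{lema}

\begin{proof}
By \eqref{size}, the system \eqref{gauged} is elliptic at $h$. So $h$ is smooth, also in the horizon charts. Let $\omega=B_{\bar g}h$. Applying $B_g$ to \eqref{gauged} and using \eqref{ident}, we find $P_g\omega=0$. The coefficients of $P_g$ involve at most two derivatives of $g$. Hence Proposition \ref{plin}(ii) and \eqref{size} give
$$\|\omega\|_*\le C\|(P_{\bar g}-P_g)\omega\|_{**}\le C\ve^{9/4}\|\omega\|_* .$$
So $\omega=0$ and $\Ric(g)=3g$. Since $g$ is static, it has the stated form, and the equations in \eqref{static} hold in the interior.

In a horizon chart, take Cartesian coordinates $(z_1,z_2)$ on the disk factor, so that $\partial_t=\kappa(z_1\partial_{z_2}-z_2\partial_{z_1})$ with $\kappa>0$. The hypersurface $\{z_2=0\}$ is the double of a collar in $M$. On it, $\gamma$ is the induced metric and $V=\kappa z_1|\partial_{z_2}|_g$ for $z_1\ge0$. Thus $\gamma$ and $V$ are smooth up to the boundary, where $V=0$. Moreover, $\gamma$ extends smoothly to the double as an even tensor, and $V$ as an odd function.
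\end{proof}

Next we compute $c(a)$. As in the method of Einstein, Infeld and Hoffmann \cite{EIH}, the main term is a flux through a large sphere around each body.

\begin{lema}\label{force}
As $\ve\to0$, uniformly for $a\in\cO$,
$$c(a)=-\frac{8\pi}{A}\,\ve^4\big(\nabla F(a)+o(1)\big).$$
\end{lema}

\begin{proof}
It suffices to argue along a sequence $\ve\to0$ for which the configurations converge in $\cO$. We denote the limit again by $a$. Fix $i$ and $e\in\R^3$. We work in the inner variables at $\xi_i$, and measure tensors with $g_S$.

Let $\hat h=\lambda_i^{-2}h$. By \eqref{size},
\begin{equation}\label{hhat}
|\hat h|+|y||\nabla\hat h|+|y|^2|\nabla^2\hat h|\le C\ve^{9/4}|y|^{-1/4}\qquad\text{for } r_i\le d\ve .
\end{equation}
Let $R=\ve^{-3/2}$ and $\zeta=\chi(|y|/R)$. The support of $\zeta$ lies in $r_i\le d\ve$. Pairing \eqref{nonlinear} with $\zeta K_e$ and using \eqref{A}, we get
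\begin{equation}\label{pair}
A\,c_i\cdot e=\int\big\langle E+Lh+\cN(h),\,\zeta K_e\big\rangle\,dm_S .
\end{equation}

By \eqref{hhat}, $|\cN(h)|\le C\ve^{9/2}|y|^{-5/2}$. So this term contributes $O(\ve^{9/2})$.

Let $L_S$ be one half of the Lichnerowicz Laplacian of $g_S$. On the support of $\zeta$ we have $\lambda_i^2\le C\ve^4|y|^{-1}$. With \eqref{inner} and \eqref{hhat}, this gives
$$|Lh-L_S\hat h|\le C\ve^{25/4}|y|^{-5/4},$$
which contributes $O(\ve^{25/4})$. By \eqref{K}, the tensor $L_S(\zeta K_e)$ is supported in $2R\le|y|\le3R$ and has size $O(R^{-4})$. Hence
$$\int\langle L_S\hat h,\zeta K_e\rangle\,dm_S=\int\langle\hat h,L_S(\zeta K_e)\rangle\,dm_S=O(\ve^{9/4}R^{-5/4})=O(\ve^{33/8}).$$
So all terms containing $h$ in \eqref{pair} are $o(\ve^4)$.

We turn to $E=\Ric(\hat g)-3\lambda_i^2\hat g$. Near $\xi_i$, the first component of $H_i$ is, at main order, $-|x|^2/2-\sum_{j\ne i}\ve^3\mu_j/r_j$. Taylor's formula gives
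$$\ve^{-4}\Theta_i\to\dot\Psi:=\big(1-\chi(|y|)\big)\,(\alpha\cdot y,\ \beta\cdot y)\quad\text{in }C^\infty_{\rm loc},$$
for some $\beta\in\R^3$, with
\begin{equation}\label{alpha}
\alpha=\frac{\mu_i}2\Big(-a_i+\sum_{j\ne i}\mu_j\frac{a_i-a_j}{|a_i-a_j|^3}\Big)=\frac12\nabla_{a_i}F(a).
\end{equation}
Since $\lambda_i^2=O(\ve^6)$, it follows that $\ve^{-4}E\to\dot R$ locally uniformly, where $\dot R$ is the derivative of $\Ric(g[\Psi_S+\eta\dot\Psi])$ at $\eta=0$. By Lemma \ref{error}, $|\ve^{-4}E|\le C|y|^{-2}$ on the support of $\zeta$. Dominated convergence yields
$$\ve^{-4}A\,c_i\cdot e\to J:=\int\langle\dot R,K_e\rangle\,dm_S .$$

The tensor $W=\dot R-\frac12(\tr\dot R)g_S$ is divergence-free, by the linearized Bianchi identity. Since $K_e=\nabla^2f_e$ is trace-free,
$$J=\int\langle W,\nabla^2f_e\rangle\,dm_S=\lim_{r\to\infty}\int_{|y|=r}W(e,n)\,d\sigma .$$
Here $n=y/|y|$ and $d\sigma$ is the Euclidean area element. We have used that $W=O(r^{-2})$, that $\nabla f_e=e+O(r^{-1})$, and that $g_S$ is Euclidean up to $O(r^{-1})$.

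Write $\Psi_S=(u_S,w_S)$ and $p=2n/r^2$. Then $\partial u_S=p+O(r^{-3})$ and $\partial w_S=-p+O(r^{-3})$. For $r\ge3$, linearizing \eqref{ricci} gives, up to $O(r^{-3})$,
$$\dot R_{00}=-p\cdot(\alpha+\beta),\qquad \dot R_{\rm sp}=-2(p\otimes\alpha+\alpha\otimes p)+p\cdot(\alpha+\beta)\,I .$$
To the same order, $\tr\dot R=-4\,p\cdot\alpha+2\,p\cdot(\alpha+\beta)$. Thus $\beta$ cancels in the spatial block of $W$:
$$W_{\rm sp}=-2\big(p\otimes\alpha+\alpha\otimes p-(p\cdot\alpha)I\big)+O(r^{-3}).$$
Since $p$ is parallel to $n$, we get $W(e,n)=-4r^{-2}\,\alpha\cdot e+O(r^{-3})$. Hence $J=-16\pi\,\alpha\cdot e$, and \eqref{alpha} completes the proof.
\end{proof}

\section{The proof of Theorem \ref{teo1}}\label{s6}

We prove a sharper statement, in the setting of Section \ref{s2}, and then choose the configuration.

\begin{teo}\label{teo2}
Assume {\rm(H1)} and {\rm(H2)}. For every small $\ve>0$ there are $a^\ve\in\cO$ and a $G$-invariant solution $(\gamma,V)$ of \eqref{static} on
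$$M=\big\{x\in\R^3:\ |x|\le2,\ |x-\ve a_i^\ve|\ge\tfrac12\ve^3\mu_i\text{ for all }i\big\}$$
with the following properties.

{\rm(i)} $a^\ve\to a^*$ as $\ve\to0$.

{\rm(ii)} $V^2dt^2+\gamma=\bar g+h$, where $\bar g$ is given by \eqref{ansatz} and $\|h\|_*\le C\ve^3$.

{\rm(iii)} If the points $a_i^*$ do not lie on a line, the isometry group of $(M,\gamma)$ is finite.
\end{teo}

\begin{proof}
By (H2), the map $\nabla F:\cO\to\cS$ has Brouwer degree $\pm1$ at $0$. By Proposition \ref{pnon} and Lemma \ref{force}, the continuous maps $-\frac{A}{8\pi}\ve^{-4}c$ converge uniformly to it. So for small $\ve$ the map $c$ has a zero $a^\ve$. As $a^*$ is the only zero of $\nabla F$ in $\cO$, we have $a^\ve\to a^*$. Lemma \ref{recover} gives the solution, with (i) and (ii).

Suppose that (iii) fails along a sequence $\ve\to0$. The isometry group of $(M,\gamma)$ is a compact Lie group. So there are nonzero Killing fields $X_\ve$ whose flows preserve each boundary component.

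Use the variable $z=x/\ve$. By \eqref{ansatz} and \eqref{size}, the metrics $\ve^{-2}\gamma$ are uniformly equivalent to $|dz|^2$, and they converge to it in $C^2_{\rm loc}(\R^3\setminus\{a_1^*,\dots,a_N^*\})$. In particular, the distance to the $i$-th inner horizon converges locally uniformly to $|z-a_i^*|$.

Normalize $X_\ve$ so that $|X_\ve|+|\nabla X_\ve|=1$ at a fixed point $z_0\notin\{a_i^*\}$, in the rescaled metric. The second derivatives of a Killing field are bounded by the curvature times the field. Hence a subsequence converges to a nonzero Euclidean Killing field $X$. Its flow preserves each function $|z-a_i^*|$, so $X(a_i^*)=0$ for all $i$. But the zero set of a nonzero Killing field of $\R^3$ is empty or a line. This contradiction proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $G=O(2)$ be the group fixing the $x_1$-axis pointwise. It contains the reflections $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$. A skew-symmetric matrix commuting with both is zero, so (H1) holds. The space $\cS$ consists of the configurations on the axis, and we identify it with $\R^N$.

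On the convex set $\{a_1<\dots<a_N\}$, the function $F$ in \eqref{F} has negative definite Hessian. It tends to $-\infty$ when two points collide and when $|a|\to\infty$. So it has a nondegenerate interior maximum $a^*$, which is Moulton's collinear central configuration \cite{Mo}. Thus (H2) holds and Theorem \ref{teo2} applies.

For $\bar g$, the outer horizon has area $4\pi$. By \eqref{gS} and \eqref{inner}, the $i$-th inner horizon has area $64\pi\lambda_i^2=16\pi(\ve^3\mu_i)^2(1+O(\ve^2))$. By \eqref{size}, the correction $h$ changes these areas by factors $1+O(\ve^{9/4})$.

Finally, let $N\ge3$ and let the masses be equal. Place the points at the vertices of a regular $N$-gon of radius $r$, centered at the origin in the plane $x_3=0$, with one vertex on the $x_1$-axis. Let $G$ be its full symmetry group in $O(3)$. It contains the two reflections above, so (H1) holds. The space $\cS$ is the line parametrized by $r$. For $r>0$ we have $F=-A_1r^2-A_2/r$ with $A_1,A_2>0$, and this has a nondegenerate maximum. The vertices are not collinear, so Theorem \ref{teo2}(iii) gives a solution with a finite isometry group.
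\end{proof}

\end{document}
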